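\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Universality of ODE blowup]{Universality of ODE blowup for all powers in $\R^2$, and almost everywhere for the $u^5$ wave equation in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the focusing wave equation $\Box u=|u|^{p-1}u$ on $\R^{2+1}$ with any $p>1$, we prove that every singularity which forms at the first blowup time has the ODE profile. No symmetry, sign or smallness is assumed. Up to a Lorentz transformation, the same holds wherever the blowup surface has a spacelike supporting plane. On $\R^{3+1}$ we obtain this for $p\le 11/3$, and at almost every spacelike point for all $p\le5$. The main tool is a Lyapunov functional which continues to exist beyond the conformal exponent.
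\end{abstract}

\maketitle

\section{Introduction}

The focusing wave equation in $\R^N$
\begin{equation}\label{eq}
\Box u=|u|^{p-1}u,\qquad \Box=\p_t^2-\Delta,
\end{equation}
is locally well-posed in $\HH:=H^1\times L^2$ for all $p>1$ if $N=2$, and for $1<p\le5$ if $N=3$. Real data in $\HH_{\rm loc}$ have a maximal development $\MM=\{0<t<T(x)\}$. Unless the solution is global, $T$ is a $1$-Lipschitz function, whose graph $\Sigma$ is the blowup surface. The simplest blowup solutions come from the ODE $u''=u^p$ and its Lorentz transforms:
\[
K_\ell(t,x)=\kappa\,\frac{(1-|\ell|^2)^{a/2}}{(\ell\cdot x-t)^{a}},\qquad a=\frac2{p-1},\quad \kappa^{p-1}=a(a+1),\quad |\ell|<1 .
\]
They dominate in numerical experiments \cite{BCT}, and their stability is well understood, see \cite{MZ5,DS,Don,KL}.

For $N=3$ and $p=5$ there are other mechanisms. Krieger, Schlag and Tataru \cite{KST} found solutions which concentrate the ground state at any rate from a continuum of powers. Donninger, Huang, Krieger and Schlag \cite{DHKS} showed that the rate may oscillate forever, and asked which blowup dynamics can occur. Further, nonradial, scenarios appear in \cite{Kad,CHS}.

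One expects that exotic singularities cannot form at the first blowup time when the power is energy subcritical. For the heat equation this is the theorem of Giga and Kohn \cite{GK}, completed in \cite{GMS}. For \eqref{eq}, Merle and Zaag identified the profile at non-characteristic points in one dimension \cite{MZ3}, and for radial solutions away from the origin \cite{MZ4}. Without symmetry they determined the rate \cite{MZ1,MZ2} up to the conformal exponent $p_c=1+\frac4{N-1}$, by means of the Lyapunov functional of Antonini and Merle \cite{AM}. That functional does not exist for $p>p_c$. The bounds in \cite{KSV,HZ1,HZ2} for this range miss the ODE rate by a power. See also the conditional result \cite{Kaa} and the survey \cite{Z}.

We settle the question in the plane, for the entire range $1<p<\infty$. Given $X_0=(T(x_0),x_0)\in\Sigma$, put
\[
u^\la(t,x):=\la^a\,u\big(T(x_0)+\la t,\;x_0+\la x\big).
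\]

\begin{thm}\label{main}
Let $N=2$ and $1<p<\infty$, or $N=3$ and $1<p\le\frac{11}3$. Suppose that for some $|\ell|<1$
\begin{equation}\label{supp}
T(x)\ge T(x_0)+\ell\cdot(x-x_0)-o(|x-x_0|)\quad\text{as } x\to x_0 .
\end{equation}
Then there is a sign such that $u^\la\to\pm K_\ell$ in $H^1_{\rm loc}(\{t<\ell\cdot x\})$ as $\la\to0$. If $\ell=0$, then with $\tau=T(x_0)-t\to0+$,
\begin{equation}\label{profile}
\big(\tau^a u,\ \tau^{a+1}u_t\big)(t,x_0+\tau y)\longrightarrow\pm(\kappa,a\kappa)\quad\text{in }\HH_{\rm loc}(\R^N_y).
\end{equation}
In particular, \eqref{profile} holds at every singular point at the first blowup time.
\end{thm}

Condition \eqref{supp} holds at every local minimum of $T$, and wherever $T$ is differentiable with $|\nabla T|<1$. It would not suffice to assume that $x_0$ is non-characteristic, as the self-similar solutions of the cubic equation in \cite{BBMW} show. The conclusion also fails for $N=3$, $p=5$, since the rescalings of the solutions in \cite{KST,DHKS} have bounded energy norm. Our second result says that even for the quintic equation such points are exceptional.

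\begin{thm}\label{ae}
Let $N=3$ and $1<p\le5$. For almost every $x_0$ with $|\nabla T(x_0)|<1$ one has $u^\la\to\pm K_\ell$ in $H^1_{\rm loc}(\{t<\ell\cdot x\})$ as $\la\to0$, where $\ell=\nabla T(x_0)$.
\end{thm}

We do not know whether Theorem~\ref{main} holds for $N=3$ and $\frac{11}3<p<5$.

The proof of Theorem~\ref{main} leaves the light cone. By \eqref{supp}, the limits of $u^\la$ are defined on a whole half-space. In similarity variables we weight their energy by
\[
\Phi(y)=\int_0^1(1-\sigma|y|^2)_+^{\eps/2}\,\sigma^{\frac{N-1}2}(1-\sigma)^{-\frac12}\,d\sigma,\qquad \eps=2a+2-N,
\]
which is an average over all cones wider than the light cone. For this particular weight, a virial correction removes every undifferentiated term from the energy identity. What remains is a quadratic form in the gradient. For $p>p_c$ the form is indefinite, with unbounded coefficients, near the light cone. We repair it by a dilation multiplier with a second weight $F$. In the plane, $F$ is a constant multiple of $(1-|y|)|\nabla\Phi|^2/\Phi$, and this works for all $p\ge p_c=5$.

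Several ingredients are borrowed. The combination of a weighted energy with a Pohozaev identity goes back to \cite{GK}, and the dilation multiplier is that of \cite{AM,KSV}. The a priori bounds in Section~\ref{sec:limit} localize Levine's virial argument \cite{Lev} by the test function method \cite{MP}, and use the classical positivity of the null momentum flux through a null hyperplane. Section~\ref{sec:ae} uses the adapted distance and the area integral from the boundary theory of harmonic functions \cite{Dah,St}.

\section{The limiting solutions}\label{sec:limit}

\subsection{Generalities}
We write $u[t]=(u(t),u_t(t))$, $\p=(\p_t,\nabla)$, $B_R=\{|x|<R\}$, and
\[
\eps=2a+2-N,\qquad \theta=\frac1{N+\eps}=\frac12-\frac1{p+1},\qquad \gamma=1-2\theta=\frac2{p+1}.
\]
The equation is energy subcritical if $\eps>0$, and superconformal if $\eps<1$.

A \emph{solution} on an open set satisfies, locally, $u[\cdot]\in C_t\HH$ and $|u|^p\in L^1_tL^2_x$. This notion is Lorentz invariant. Indeed, by Duhamel's formula $u$ is locally an integrable superposition of finite energy free waves cut off to half-spaces, and these obey the Sobolev and Strichartz bounds in every frame. We use the following consequence of the local theory and of finite speed of propagation, see \cite{LS} and \cite[Section 2]{KSV}.

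\smallskip
\noindent\textbf{(S)} \emph{There is $\delta_0>0$ with the following property. If $-1\le t_1<0$ and $\|u[t_1]\|_{\HH(B_4)}\le\delta_0$, then $u$ extends as a solution to $(t_1,1)\times B_1$, with $\|u[\cdot]\|_{L^\infty\HH}+\|u\|_{L^4L^{12}}\le1$ there. In particular, the origin is not a blowup point.}
\smallskip

Put
\[
e=\tfrac12|\p u|^2-\tfrac1{p+1}|u|^{p+1},\qquad g=|\p u|^2+|u|^{p+1}.
\]
For every constant vector field $L$, solutions satisfy
\begin{gather}
\p_t(u_tLu)-\dv(Lu\,\nabla u)=L(u_t^2-e),\label{em}\\
\tfrac12\Box(u^2)=u_t^2-|\nabla u|^2+|u|^{p+1}\label{vir}
\end{gather}
in the sense of distributions. The case $L=\p_t$ is the energy identity $\p_te=\dv(u_t\nabla u)$. By \eqref{vir}, $e+\frac{1-\theta}4\Box(u^2)\ge\frac\theta2g$. Hence for $0\le\psi\in C_c^2$,
\begin{align}
\iint\psi e&\ge\frac\theta2\iint\psi g-\iint u^2|\Box\psi|,\label{co1}\\
\iint\psi|u|^{p+1}&\le\iint\psi|\nabla u|^2+\iint u^2|\Box\psi|.\label{co2}
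\end{align}
We call $\psi$ \emph{adapted to the scale $h$} if $0\le\psi\lesssim1$ and $h^j|\p^j\psi|\lesssim\psi^{1-j\theta}$ for $j=1,2$. Products of adapted functions are adapted. For such $\psi$ and any $\eta>0$, Young's inequality gives
\begin{equation}\label{young}
u^2\big(|\Box\psi|+h^{-2}\psi\big)\le Ch^{-2}\psi^\gamma u^2\le\eta\,\psi|u|^{p+1}+C_\eta h^{-2a-2}.
\end{equation}
All cutoffs below are chosen to be adapted. Monotone cutoffs of one variable are chosen so that the modulus of the derivative is adapted as well. It suffices to make them vanish to a high finite order.

From now until the end of Section~\ref{sec:lyap}, $N$ and $p$ are as in Theorem~\ref{main}. After a Poincar\'e transformation, $X_0=0$ and the plane in \eqref{supp} is $\{t=0\}$. With $\tau=-t$, the solution is then defined on a truncated cone $\{0<\tau\le\tau_R,\ |x|\le R\tau\}$ for every $R$. Convergence of solutions will mean convergence in $C_{\rm loc}((-\infty,0);\HH_{\rm loc})$.

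\begin{prop}\label{limit}
Every sequence $\la_n\to0$ has a subsequence along which $u^{\la_n}$ converges to a solution $U$ on $\{t<0\}$. Each such limit satisfies
\begin{equation}\label{two}
\sup_{\la>0}\ \sup_{x_1\in\R^N}\|U^\la[-1]\|_{\HH(x_1+B_1)}<\infty,\qquad \inf_{\la>0}\|U^\la[-1]\|_{\HH(B_4)}\ge\delta_0 .
\end{equation}
Moreover, the family $\{U^\la\}_{\la>0}$ is precompact.
\end{prop}

We prove this in Section~\ref{sec:pf}.

\subsection{The estimate in wide cones}

\begin{lem}\label{wide}
Let $R\ge2/\theta$ and let $u$ be a solution near $\{0<\tau\le1,\ |x|\le3R\tau\}$. Let $M$ be the integral of $g$ over the part $\tau\ge\frac12$ of this set. Then for $h\le\frac18$,
\[
\int_h^{2h}\int_{|x|\le R\tau}g\,dx\,d\tau\le C_R\big(h^{1-\eps}+hM\big).
\]
\end{lem}

\begin{proof}
Let $c=\frac1{3R}\le\frac\theta6$ and $\varphi=G\big((c^2|x|^2+h^2)/\tau^2\big)$. Here $G=1$ on $[0,\frac12]$, $G'<0$ on $(\frac12,1)$ and $G=0$ on $[1,\infty)$. Then $\psi:=\p_\tau\varphi\ge0$ and $|\nabla\varphi|\le2c\psi$. Let $\chi(\tau)$ equal $1$ for $\tau\le\frac12$ and $0$ for $\tau\ge1$. Testing the energy identity with $\chi\varphi$ gives
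\[
\iint\chi\psi e\le c\iint\chi\psi g+CM .
\]
We have $|\Box(\chi\psi)|\lesssim\tau^{-3}(\tau\chi\psi)^\gamma$. Thus \eqref{co1} and Young's inequality, as in \eqref{young}, yield
\[
\iint\chi\psi g\lesssim M+\int_h^1\tau^{N-2a-3}\,d\tau\lesssim M+h^{-\eps}.
\]
Finally, $\psi\gtrsim h^{-1}$ where $\frac58\le h^2/\tau^2\le\frac34$ and $|x|\le R\tau$. The claim follows by using a bounded number of comparable values of $h$.
\end{proof}

\subsection{Bounds at fixed times}

\begin{lem}\label{fixed}
Let $u$ be a solution in the unit ball of $\R^{1+N}$ with $\iint g\le K$. Then $\|u[\cdot]\|_{L^\infty\HH}+\|u\|_{L^4L^{12}}\le C_K$ on a cylinder about the origin whose size depends only on $K$.
\end{lem}

\begin{proof}
Let $|\nu|=1$ and $L=\p_t+\nu\cdot\nabla$. Test \eqref{em} with $\chi\,G(t-\nu\cdot x)$, where $\chi$ is a fixed cutoff. Since $L(t-\nu\cdot x)=0$,
\[
\iint\chi\,G'(t-\nu\cdot x)\,(Lu)^2\lesssim K\|G\|_\infty .
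\]
Take $G$ increasing and of size one, with $G'=h^{-1}$ on $[-2h,2h]$. Sum over the coordinate directions and their opposites. On the spacetime ball $Q_h$ of radius $h\le\frac12$ this gives $\iint_{Q_h}|\p u|^2\lesssim Kh$. By Poincar\'e's inequality, the means of $u$ over $Q_h$ and $Q_{h/2}$ differ by $O_K(h^{1-N/2})$. Summing dyadically, we get $\iint_{Q_h}u^2\le C_Kh^3\log^2h$. Therefore
\[
\iint_{Q_5}|\p u^h|^2+|u^h|^2\le C_K\,h^\eps\log^2h .
\]
For small $h=h(K)$, (S) applies to $u^h$ at some time $t_1\in(-1,-\frac12)$.
\end{proof}

\subsection{Proof of Proposition \ref{limit}}\label{sec:pf}
Let $u_n=u^{\la_n}$. By Lemma~\ref{wide} and scaling,
\begin{equation}\label{avg}
\limsup_{n\to\infty}\int_h^{2h}\int_{|x|\le R\tau}g(u_n)\le C_Rh^{1-\eps}\qquad\text{for all }h,R>0 .
\end{equation}
By Lemma~\ref{fixed}, $u_n$ is locally bounded in $L^\infty\HH$ and in $L^4L^{12}$. Moreover, $\|\p u_n(-h)\|_{L^2(B_{2h})}\le Ch^{-\eps/2}$ for $n\ge n(h)$. A subsequence converges locally in $C_tL^2$. It then converges in $L^pL^{2p}$, by interpolation with the Sobolev bounds if $N=2$ and with $L^4L^{12}$ if $N=3$. Hence the nonlinearities converge locally in $L^1L^2$.

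Apply the linear energy inequality to $u_n-u_m$ in the cone with base $\{-h\}\times B_{2h}$. On any compact subset of $\{t<0\}$ and for all large $h$, it gives
\[
\limsup_{n,m\to\infty}\|\p(u_n-u_m)\|_{L^\infty L^2}\le Ch^{-\eps/2}.
\]
Letting $h\to\infty$ proves convergence to a solution $U$.

The bound \eqref{avg} passes to $U$ and is scale invariant. So the same argument shows that $\{U^\la\}$ is precompact. Next, apply Lemma~\ref{wide} to $U$ with vertex $(0,x_1)$, starting from a scale much larger than $|x_1|$. By \eqref{avg}, the rescaled quantity $M$ is bounded independently of $x_1$. Together with Lemma~\ref{fixed} this gives the upper bound in \eqref{two}. The lower bound holds for $u^{\la\la_n}$ by (S), and passes to the limit. \qed

\section{Construction of a Lyapunov functional}\label{sec:lyap}

\subsection{Similarity variables}
Let $U$ be a solution on $\{t<0\}$. Put
\[
y=x/\tau,\quad s=-\log\tau,\quad w=\tau^aU,\quad D=\p_s+y\cdot\nabla=\tau\p_t,\quad z=Dw .
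\]
In this section $\nabla$ refers to $y$, and $r=|y|$. The equation becomes
\begin{equation}\label{weq}
Dz+(2a+1)z-\Delta w+V'(w)=0,\qquad V(w)=\tfrac{a(a+1)}2w^2-\tfrac1{p+1}|w|^{p+1}.
\end{equation}
The upper bound in \eqref{two} says that $(w,z)(s)$ is bounded in the uniformly local space $\HH_{\rm ul}$.

\begin{prop}\label{lyap}
There are a function $c(y)$, positive almost everywhere, and an even functional $\EE$ on $\HH_{\rm ul}$ with the following properties. On bounded sets, $\EE$ is bounded and is continuous for the topology of $\HH_{\rm loc}$. For every solution with $(w,z)$ bounded in $\HH_{\rm ul}$, and all $s_1<s_2$,
\begin{equation}\label{mono}
\EE(s_1)-\EE(s_2)\ge\int_{s_1}^{s_2}\int_{\R^N}c(y)\big(z^2+|\nabla w|^2\big)\,dy\,ds .
\end{equation}
\end{prop}

The proof occupies Sections \ref{sec:weight}--\ref{sec:lyappf}.

\subsection{The weight}\label{sec:weight}
Let $d\nu=\sigma^{\frac{N-1}2}(1-\sigma)^{-\frac12}d\sigma$ and $Q=1-\sigma r^2$. All integrals in $d\nu$ extend over $\{0<\sigma<1,\ Q>0\}$. Define
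\begin{gather*}
\Phi=\int Q^{\eps/2}d\nu,\qquad m=-\Phi'=\eps r\int\sigma Q^{\eps/2-1}d\nu,\\
E=\eps\Phi,\qquad P=E+rm=\eps\int Q^{\eps/2-1}d\nu,
\end{gather*}
and abbreviate $n=N+1$, $b=1-\eps$, $\om=r^2-1$. The substitution $\xi=Q$ gives
\begin{equation}\label{Pxi}
P=\eps r^{-N}\int_{\max(0,-\om)}^1\xi^{\eps/2-1}(1-\xi)^{\frac{N-1}2}(\xi+\om)^{-\frac12}\,d\xi .
\end{equation}

\begin{lem}\label{weight}
The function $\Phi$ is positive and continuous. It is smooth in $y$ for $r\ne1$, where
\begin{equation}\label{ode}
(1-r^2)\Big(\Phi''+\frac nr\Phi'\Big)-br\Phi'+\eps n\Phi=0 .
\end{equation}
Near infinity, $r^n\Phi$ is a smooth positive function of $r^{-2}$. Near $r=1$ one has $P\lesssim|\om|^{-\beta}$ for some $\beta<\frac12$, and $P$ is continuous if $\eps>1$. Finally,
\begin{equation}\label{ineq}
\begin{aligned}
&m<rP,&&(1-r^2)P\le E&&\text{for }0<r<1,\\
&m<P/r,&&rm\ge n\Phi&&\text{for }r>1 .
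\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
For $r<1$, Euler's integral shows that $\Phi$ is a multiple of ${}_2F_1(\frac n2,-\frac\eps2;\frac{n+1}2;r^2)$. For $r>1$,
\[
\Phi=r^{-n}\int_0^1\sigma^{\frac{N-1}2}(1-\sigma)^{\eps/2}(1-\sigma r^{-2})^{-\frac12}d\sigma
\]
is a multiple of $r^{-n}\,{}_2F_1(\frac n2,\frac12;\frac{n+2+\eps}2;r^{-2})$. These are solutions, at $0$ and at $\infty$, of the same hypergeometric equation in $r^2$, and that equation is \eqref{ode}. The last formula also gives the behavior at infinity. It shows that $r^n\Phi$ decreases, which means $rm\ge n\Phi$. The other inequalities in \eqref{ineq} follow from $\sigma<\min(1,r^{-2})$ and $Q\ge1-r^2$.

For $\eps>1$, continuity of $P$ follows from \eqref{Pxi} by dominated convergence in the variable $\min(\xi,\xi+\om)$. For $\eps\le1$ take $\frac{1-\eps}2<\beta<\frac12$. The larger of $\xi$ and $\xi+\om$ is at least $|\om|$. So the integrand in \eqref{Pxi} is at most $|\om|^{-\beta}\min(\xi,\xi+\om)^{\beta+(\eps-3)/2}$, and the last exponent exceeds $-1$.
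\end{proof}

Define a function $H$ and a distribution $H_1$ by
\[
H=\dv(y\Phi)=\theta^{-1}\Phi-P,\qquad H_1=y\cdot\nabla H+bH .
\]
Then
\begin{equation}\label{adj}
(2a+2)H+\Delta H-\dv(yH_1)=0\qquad\text{in }\mathcal D'(\R^N).
\end{equation}
Indeed, the left-hand side is the divergence of a radial field with component $(N+\eps)r\Phi+(1-r^2)H'-brH$. For $r\neq1$ this is $r$ times the left-hand side of \eqref{ode}. There is no singular contribution at $r=1$, because $H$ is locally integrable and $(1-r^2)H$ tends to zero there.

\subsection{The dissipation}
We first compute formally. With $\fe=\frac12(z^2+|\nabla w|^2)+V(w)$, equation \eqref{weq} gives
\begin{equation}\label{four}
\begin{aligned}
D\fe&=-(2a+1)z^2-|\nabla w|^2+\dv(z\nabla w),\\
D(z\nabla w)&=-(2a+2)z\nabla w+\dv(\nabla w\otimes\nabla w)+\nabla(z^2-\fe),\\
D(wz)&=z^2-|\nabla w|^2-(p+1)V+(a+1)w^2-(2a+1)wz+\tfrac12\Delta(w^2),\\
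D(w^2)&=2wz .
\end{aligned}
\end{equation}
Let $F(r)$ be absolutely continuous, put $f=-F'$, and assume $|F|+r|f|=O(r^{-N-2})$ at infinity. Set
\begin{equation}\label{Edef}
\EE=\int\Phi\,\fe+\frac1{p+1}\Big(\int Hwz-\frac12\langle H_1,w^2\rangle\Big)+\int F\,(\fe-z\,y\cdot\nabla w).
\end{equation}
We differentiate using the rule $\frac d{ds}\int\chi\,k=\int\chi\,Dk+\int\dv(y\chi)\,k$. In the terms without $F$, the potential $V$ cancels by the definition of $H$. The term $wz$ cancels by the definition of $H_1$, and $w^2$ cancels by \eqref{adj}. The coefficients of $z^2$ and $|\nabla w|^2$ are
\[
(1-\theta)H-(2a+1)\Phi=-(1-\theta)P,\qquad \theta H-\Phi=-\theta P .
\]
In the last integral of \eqref{Edef}, the two multiples of $\fe$ cancel. The outcome is
\begin{equation}\label{dE}
\frac{d\EE}{ds}=-\int\DD\,dy,
\end{equation}
where
\[
\DD=P\big((1-\theta)z^2+\theta|\nabla w|^2\big)-mzw_r+(z-rw_r)\big(f\,(rz-w_r)-bFz\big).
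\]
The angular derivatives enter $\DD$ with the positive coefficient $\theta P$. In the variables $z_\pm=\frac12(z\mp w_r)$ the rest of $\DD$ equals $c_-z_-^2+2c_0z_-z_++c_+z_+^2$, where
\begin{equation}\label{coef}
\begin{aligned}
c_-&=P-m-(r-1)^2f+(r-1)bF,\\
c_+&=P+m+(r+1)^2f-(r+1)bF,\\
c_0&=\gamma P-bF .
\end{aligned}
\end{equation}
We call $F$ \emph{good} if this form is positive definite for almost every $r$. The next three subsections produce a good $F$.

\subsection{Subconformal powers}
Let $\eps>1$. For $r\ge1$ take $F=\int\frac\sigma{1-\sigma}Q^{\eps/2}d\nu$. Then $c_\pm$ and $c_0$ are the integrals against $(1-\sigma)^{-1}Q^{\eps/2-1}d\nu$ of
\[
(\eps-1)(1\pm\sigma r)^2+A_\pm\quad\text{and}\quad(\eps-1)\big(\gamma(1-\sigma)+\sigma Q\big)+\gamma(1-\sigma),
\]
respectively, where $A_\pm=(1\pm\sigma r)^2-\sigma Q(1\pm r)$. The terms with the factor $\eps-1$ define a nonnegative form, since $1-\sigma+\sigma Q=1-\sigma^2r^2$. The other terms define a positive definite form. Indeed, $A_->0$ and $Q\le1-\sigma$, so that
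\[
A_-A_+=(1-\sigma)^2+\sigma^2r^2Q\big(4(1-\sigma)-Q\big)>\gamma^2(1-\sigma)^2 .
\]

For $r<1$ take $F=F(1)+M_1(1-r)+M_2(1-r^2)^{\frac{\eps-1}2}$. First let $M_2=0$. As $r\to1-$ we have $c_-\to E(1)$ and $c_+\to4M_1+O(1)$, while the limit of $c_0$ does not depend on $M_1$. So for large $M_1$ the form is definite on some interval $[r_0,1)$. On the line $z=rw_r$ the form does not depend on $F$, and by \eqref{ineq} it equals
\[
\big(E-(1-\theta)(1-r^2)P\big)w_r^2\ge\theta Ew_r^2 .
\]
The term with $M_2$ adds $M_2(\eps-1)(1-r^2)^{\frac{\eps-3}2}(z-rw_r)^2$. Hence for large $M_2$ the form is definite on $[0,r_0]$ as well.

\subsection{The remaining powers in two dimensions}
Let $N=2$ and $0<\eps\le1$. Then $n=3$, $\theta=\frac1{2+\eps}$ and $\gamma=\eps\theta$. We claim that
\[
F=2k(1-r)\,\frac{m^2}\Phi,\qquad k=\frac{\theta^2}7,
\]
is good. Note that $k\le\frac1{28}$ and $k\eps\le\frac1{63}$. Put
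\[
\mu=m/\Phi,\qquad q=(r-1)\mu,\qquad Z=(r^2-1)\mu^2 .
\]
Equation \eqref{ode} implies
\begin{equation}\label{ric}
Z'=2\Big(\mu-\frac3r\Big)(\eps r\mu+Z).
\end{equation}
Since $F=-2kZ\Phi/(1+r)$, we have
\[
f=\frac{2k\Phi}{1+r}\Big(S-\frac Z{1+r}\Big),\qquad S:=Z'-\mu Z=2\eps\mu(r\mu-3)+Z\Big(\mu-\frac6r\Big).
\]
By Lemma~\ref{weight}, $F$ is continuous at $r=1$, $f$ is integrable, and both decay as required. Substitution into \eqref{coef} gives
\begin{align*}
c_-/\Phi&=\eps+q-2k\,\tfrac{(r-1)^2}{1+r}\,S+2kq^2\big(\tfrac{r-1}{r+1}-b\big),\\
c_+/\Phi&=\eps(1-2kZ)+(1+r)(\mu+2kS),\\
c_0/\Phi&=\gamma(\eps+r\mu)+2kbq\mu .
\end{align*}

\emph{The region $r>1$.} Here $j:=r\mu-3\ge0$. By \eqref{ric}, $Z$ increases to its limit $9$. Hence $0\le q\le3$ and
\[
\mu(2\eps j-9)\le S\le2\eps r\mu^2+\mu Z,
\]
where the lower bound uses $\mu(\frac6r-\mu)\le9r^{-2}$. It follows that
\begin{align*}
c_-/\Phi&\ge\eps+q-2kq\,(2\eps q+q^2+bq)\ge\eps+q\big(1-2k(12+3\eps)\big)\ge\eps+\tfrac q7,\\
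c_+/\Phi&\ge(1+r)\mu\,(1-18k+4k\eps j).
\end{align*}
Divide the form by $\Phi$ and subtract the nonnegative form
\[
\tfrac q7\,z_-^2+4kbq\mu\,z_-z_++28k^2q\mu^2\,z_+^2 .
\]
The remaining coefficient of $z_-^2$ is at least $\eps$, and that of $2z_-z_+$ lies between $0$ and $\eps\theta(j+4)$. Since $q\mu=\frac Z{1+r}\le\frac94(1+r)$, we have $28k^2q\mu^2\le\frac94k(1+r)\mu$. Also $(1+r)\mu=2r\mu-q\ge2j+3$ and $(2+\eps)^2-\frac{81}{28}\ge6\eps$. So the remaining coefficient of $z_+^2$ is at least
\[
(2j+3)\big(1-\tfrac{81}4k+4k\eps j\big)\ge\eps\theta^2(2j+3)\big(6+\tfrac47j\big)>\eps\theta^2(j+4)^2 .
\]
Thus the form is positive definite.

\emph{The region $r<1$.} By \eqref{ineq}, $0\le-Z\le\eps r\mu$, and so $|q|\le\eps/2$. Wherever $Z<-3\eps$ we must have $r\mu>3$, and then $Z'\ge0$ by \eqref{ric}. As $Z(0)=0$, it follows that $Z\ge-3\eps$. Writing $S=2\eps r\mu^2-\frac6r(\eps r\mu+Z)+\mu Z$, we get
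\[
2\eps r\mu^2-9\eps\mu\le S\le2\eps r\mu^2 .
\]
With $\rho=r\mu$ these bounds give
\begin{gather*}
c_-/\Phi\ge\eps-|q|-4kq^2\ge\eps-\tfrac98|q|\ge\tfrac7{16}\eps,\\
c_+/\Phi\ge\eps+\tfrac{10}7\rho+8k\eps\rho^2,\qquad |c_0|/\Phi\le\gamma(\eps+\rho).
\end{gather*}
Moreover, $|q|\rho=\frac r{1+r}|Z|\le\frac32\eps$. Since $\gamma\le\frac13$, we conclude that
\[
\frac{c_-c_+}{\Phi^2}\ge\frac7{16}\eps^2+\Big(\frac58-\frac3{14}\Big)\eps\rho+\frac87\gamma^2\rho^2>\gamma^2(\eps+\rho)^2 .
\]
This proves the claim.

\subsection{The range $3\le p\le\frac{11}3$ in three dimensions}
Now $\frac12\le\eps\le1$, $\frac14\le\theta\le\frac27$ and $\frac37\le\gamma\le\frac12$. Put $\eta=bF$ and
\[
J=4rE+2\om m=2\eps r\int Q^{\eps/2-1}(Q+1-\sigma)\,d\nu .
\]
Expanding \eqref{coef} gives
\begin{multline}\label{det}
c_-c_+-c_0^2=(E-\eta)^2+\eta\big(2\gamma P-(1+r^2)\eta\big)\\
+J\big(f+\tfrac m2\big)+f\om(2r\eta-f\om)-\gamma^2P^2 .
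\end{multline}

\emph{Bounds for the weight.} The number $E_1=E(1)=\frac{4\eps}{(1+\eps)(3+\eps)}$ satisfies
\[
E_1\ge2\gamma^2,\qquad E_1\ge\tfrac8{21},\qquad E_1\ge0.21+0.26\eps^2 .
\]
The first inequality is equivalent to $(1-\eps)(\eps^2+2\eps-1)\ge0$. The others need only be checked at the endpoints, since $E_1$ is concave in $\eps$. We use $Q+1-\sigma\ge2\sqrt{Q(1-\sigma)}$ for $r>1$, and $x^{1/4}(1+x^{-1})\ge\frac74$ with $x=Q/(1-\sigma)\ge1$ for $r<1$. This gives
\[
J\ge4r^{-3}E_1\quad(r>1),\qquad J\ge\tfrac72rE_1\quad(r<1).
\]
The measure $\nu$ has mass $\frac43$ and mean $\frac45$. Jensen's inequality and \eqref{Pxi} give
\begin{equation}\label{Plow}
P\ge\tfrac{4\eps}3\big(1-\tfrac45r^2\big)^{\frac\eps2-1}\quad(r<1),\qquad P\ge\tfrac43r^{-4}\quad(r>1).
\end{equation}
We also have the upper bounds
\begin{equation}\label{Pup}
\begin{aligned}
r^3P&\le\tfrac12\int_0^1\xi^{-\frac34}(\xi+\om)^{-\frac12}(1-\xi)\,d\xi\le Y_+:=3.71\,\om^{-\frac14}-2,\\
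rP&\le\eps\int_0^1\xi^{-\frac12}(\xi+|\om|)^{-\frac34}(1-\xi)\,d\xi\le\eps Y_-,\quad Y_-:=5.25\,|\om|^{-\frac14}-3.9,
\end{aligned}
\end{equation}
for $0<\om<\frac13$ and $-\frac14<\om<0$, respectively. For the first line, the substitution $\xi=x^{2/\eps}$ shows that \eqref{Pxi} decreases with $\eps$. For the second, use $\xi^{\eps/2-1}\le\xi^{-3/4}$, shift $\xi$ by $|\om|$, and note that $1-|\om|-\xi\le r^2(1-\xi)$. To estimate the resulting integrals, extend them to $(0,\infty)$ with $1-\xi$ replaced by $1-\min(\xi,1)$. The first term gives the Beta values $\mathrm B(\frac14,\frac14)<7.42$ and $\mathrm B(\frac12,\frac14)<5.25$. In the second term use $\xi+|\om|\le(1+|\om|)\max(\xi,1)$.

\emph{The choice of $F$.} Let $F(r)=\int_r^\infty f$, where
\[
f=\begin{cases}\frac14P^2,&\frac34<r^2<1,\\[2pt] \big(\frac17r^3P^2-\frac12m\big)_+,&1<r^2<\frac43,\\[2pt] 0&\text{otherwise.}\end{cases}
\]
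For $1<r^2<\frac43$ we have $P\ge5E$ by \eqref{ineq}, so that $\frac m2\ge\frac P3$. Since $Y_+>\frac73$,
\[
F(1)\le\frac12\int_0^{1/3}\Big(\frac{Y_+^2}7-\frac{Y_+}3\Big)d\om<0.37 .
\]
On $-\frac14<\om<0$, the integral of $Y_-^2$ is less than $12.1$ and the mean of $r^{-3}$ is less than $1.24$. These two functions are monotone in opposite directions. Chebyshev's inequality therefore gives
\[
F(0)-F(1)\le\frac{\eps^2}8\int_{-1/4}^0Y_-^2r^{-3}\,d\om<1.9\,\eps^2 .
\]
As $b\le\frac12$ and $b\eps^2\le\frac4{27}$, we obtain $0\le\eta<0.47$ everywhere, and $\eta<0.19$ for $r>1$.

\emph{Positivity.} Where $F=f=0$, the form is definite as soon as $m^2<\frac34P^2$. By \eqref{ineq}, this settles the region $r^2>\frac43$.

By \eqref{Plow}, $P\ge\frac34$ for $1<r^2<\frac43$ and $P\ge1.3$ for $\frac34<r^2<1$. In both regions, therefore, $c_+>0$ and the second term in \eqref{det} is nonnegative.

For $1<r^2<\frac43$ we have $\om Y_+\le1$, so that $f\om^2\le\frac17r^{-3}\le\frac18J$. Hence
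\[
c_-c_+-c_0^2>\tfrac78J\big(f+\tfrac m2\big)-\gamma^2P^2\ge\big(\tfrac12E_1-\gamma^2\big)P^2\ge0 .
\]
For $\frac34<r^2<1$ we have $J\ge3E_1$ and, by \eqref{Pup}, $2r\eta|\om|+f\om^2\le0.21+0.26\eps^2\le E_1$. Hence $c_-c_+-c_0^2>2E_1f-\gamma^2P^2\ge0$.

For $r^2<\frac34$ the form is
\[
\big((1-\theta)P-\eta\big)z^2-(m-\eta r)zw_r+\theta Pw_r^2 .
\]
It is affine in $\eta$, and definite for $\eta=0$. Let $\eta_*=(1-\theta)P(0)\ge\frac{10}{21}>0.47$. It suffices to show that the form is nonnegative for $\eta=\eta_*$. Put $x=P(0)/P\le1$. We have $\eta_*r\le\frac45rP(0)\le m\le rP$ and $4\theta(1-\theta)\ge\frac34$. So it is enough to check that
\[
r^2(1-0.7x)^2\le\tfrac34(1-x).
\]
For $x\le\frac45$ this holds because $(1-0.7x)^2\le1-x$. For $x\ge\frac45$ it holds because \eqref{Plow} gives $r^2\le\frac54(1-x^2)\le\frac52(1-x)$. Thus $F$ is good.

\subsection{Proof of Proposition \ref{lyap}}\label{sec:lyappf}
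Take a good $F$ in \eqref{Edef}. All weights in $\EE$ and all coefficients of $\DD$ are $O(r^{-N-1})$ at infinity, and the coefficients of $\DD$ are locally integrable. Near $r=1$ we move the derivative in $H_1$ onto $w^2$. The terms involving $H$ are then controlled by $\|Hw\|_{L^2(B_2)}\|(w,z)\|_{\HH(B_2)}$. By Lemma~\ref{weight}, $H$ is locally square integrable in $r$. The trace inequality on spheres therefore gives $\|Hw\|_{L^2(B_2)}\lesssim\|w\|_{H^1(B_2)}$. This proves the boundedness and continuity of $\EE$. Since $F$ is good, there is $c$ with $0<c(y)\le e^{-|y|}$ and $\DD\ge c\,(z^2+|\nabla w|^2)$ almost everywhere.

It remains to justify the computation. Regard
\[
w^2,\quad wz,\quad z^2,\quad z\nabla w,\quad \nabla w\otimes\nabla w,\quad V(w)
\]
as functions of $(t,x)$. The identities \eqref{four} hold in the sense of distributions, by \eqref{em} and \eqref{vir}. They are linear in these densities, and they commute with translations in $x$, since $D=\tau\p_t$ and $\nabla=\tau\nabla_x$. Hence they remain true when each density is convolved in $x$ with a fixed nonnegative mollifier. On compact time intervals the mollified densities are bounded with all spatial derivatives, so the derivation of \eqref{dE} is legitimate for them.

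By Fubini's theorem, the result is the average of \eqref{dE} over similarity variables centered at points $x_1$ near $0$. In each of these we bound $\DD$ from below by $c\,(z^2+|\nabla w|^2)$. This gives the average of \eqref{mono} over $x_1$. Both sides of \eqref{mono} are continuous in $x_1$, so we may shrink the mollifier to a point. \qed

\subsection{Proof of Theorem \ref{main}}
Let $U$ be a limit from Proposition~\ref{limit}. Along $U$ the function $\EE(s)$ is bounded and nonincreasing on $\R$. Hence the integral in \eqref{mono} over all of $\R$ is finite.

Consider any limit of $U^\la$ as $\la\to0$ or as $\la\to\infty$. Rescaling acts as a translation in $s$, so this limit has $z=\nabla w=0$. It is therefore a constant solution of \eqref{weq}. By \eqref{two} it is nonzero, so it equals $\pm\kappa$. Since $\EE$ is even and continuous,
\[
\lim_{s\to-\infty}\EE(s)=\EE(\kappa,0)=\lim_{s\to+\infty}\EE(s).
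\]
Now \eqref{mono} shows that $z=\nabla w=0$ for $U$ itself. Thus $U=\pm K_0$.

The curve $\la\mapsto u^\la$ is continuous, so it cannot accumulate at both $K_0$ and $-K_0$ without having a third limit point. Hence it converges. If $\ell=0$, evaluation at $t=-1$ gives \eqref{profile}. In general, we undo the Lorentz transformation. \qed

\section{Almost every point, up to the quintic power}\label{sec:ae}

Let $N=3$ and $p\le5$. In this section $\nabla=\nabla_x$, and $\delta>0$ is a small constant depending only on $p$.

\subsection{The adapted distance}
Let $X=(t_X,x_X)\in\Sigma$ have a spacelike tangent plane. In a suitable Lorentz frame, taken from a fixed countable family, this plane has slope less than $\delta/2$. Then a truncation of the cone $\{t<t_X,\ \delta|x-x_X|\le t_X-t\}$ lies in $\MM$. The set of all such $X$ is therefore a countable union of bounded sets $S$ of the following kind. After a Poincar\'e transformation and a rescaling, $S\subset\{|t|<\frac12\}$, and for each $X\in S$ the above cone, truncated at height $3$, lies in $\MM$. These transformations preserve sets of zero three-dimensional measure, so it suffices to treat one such $S$.

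Put
\[
\Gamma(x)=\max\Big(-3,\ \sup_{X\in S}\big(t_X-2\delta|x-x_X|\big)\Big),\qquad\Omega=\{-2<t<\Gamma(x)\}.
\]
Then $\Omega$ is a bounded subset of $\MM$, and the closure of $\Omega\cap\{t\le-1\}$ lies in $\MM$. The set $S$ lies on the graph of $\Gamma$, because it is disjoint from $\MM$.

Let $\Gamma_\rho$ be the convolution of $\Gamma$ with an even mollifier at scale $\rho$. Define $\rho(t,x)>0$ below the graph by $t=\Gamma_\rho(x)-\rho$. Then
\[
|\rho_t+1|+|\nabla\rho|\lesssim\delta,\qquad\rho^{j-1}|\p^j\rho|\le C_j\delta\quad(j\ge2).
\]
A derivative of $\Gamma_\rho$ of order $j\ge2$ in $(\rho,x)$, multiplied by $\rho^{j-1}$, is the convolution of $\nabla\Gamma\in L^2$ with a kernel of mean zero at scale $\rho$. By Plancherel's theorem it belongs to $L^2(dx\,d\rho/\rho)$. By the chain rule, so does $\rho^{j-1}\p^j\rho$. Let $\beta(t,x)$ be the supremum of $\rho|\p^2\rho|+\rho^2|\p^3\rho|$ over the ball of radius $\rho/10$ about $(t,x)$. Sobolev's inequality on the doubled balls gives
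\begin{equation}\label{carl}
\beta\lesssim\delta,\qquad\iint_\Omega\beta^2\rho^{-1}<\infty .
\end{equation}
Write $\langle\p v,\p v'\rangle=v_tv'_t-\nabla v\cdot\nabla v'$ and set $d=\rho\,\langle\p\rho,\p\rho\rangle^{-1/2}$. Then
\[
\langle\p d,\p d\rangle=1+O(\beta),\qquad d\,\Box d=O(\beta),\qquad|d_t+1|+|\nabla d|\lesssim\delta .
\]

\subsection{The area integral}

\begin{lem}\label{area}
The function $v=d^au$ satisfies $\iint_{\Omega\cap\{t>-1\}}d\,|\p v|^2<\infty$.
\end{lem}

\begin{proof}
Equation \eqref{eq} becomes
\[
d^2\Box v-2a\,d\,\langle\p d,\p v\rangle+V'(v)=O(\beta)\,v .
\]
Multiply by $v_t$ and put $\tilde e=\frac12d^2|\p v|^2+V(v)$. For small $\delta$ we get
\begin{equation}\label{damp}
\p_t\tilde e-\dv(d^2v_t\nabla v)+\tfrac12d\,|\p v|^2\le C\beta^2v^2/d .
\end{equation}
Test this with $\varphi=\chi(t)G(d/h)$, where $h$ is small and the cutoffs $\chi$ and $G$ increase from $0$ to $1$ on $[-\frac32,-1]$ and $[1,2]$, respectively. The term containing $\chi'$ is bounded uniformly in $h$, since it is supported in a compact subset of $\MM$. With $\psi=\chi|d_t|G'(d/h)$ we obtain
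\begin{equation}\label{test}
\frac12\iint\varphi\,d|\p v|^2+\frac1h\iint\psi\big(\tilde e-C\delta d^2|\p v|^2\big)\le C_u+C\iint\varphi\,\frac{\beta^2v^2}d .
\end{equation}
Here and below, $C_u$ is independent of $h$, and $C$ depends only on $p$.

For small $\delta$,
\[
\tilde e-C\delta d^2|\p v|^2\ge d^{2a+2}\big(e-\tfrac\theta8|\p u|^2-Cd^{-2}u^2\big).
\]
The function $(d/h)^{2a+2}\psi$ is adapted to the scale $h$, and its support has measure at most $C_uh$. By \eqref{co1} and \eqref{young}, the second term in \eqref{test} is at least $-C_u$.

For the last term, cover $\Omega$ by balls $Q_j$ whose radii are $1/100$ of the value of $\rho$ at the center, and whose doubles have bounded overlap. Let $\zeta_j$ be an adapted cutoff which equals $1$ on $Q_j$ and is supported in its double. Apply \eqref{co2} and \eqref{young} to $\varphi\zeta_j$. In terms of $v$ this gives
\[
\iint\varphi\zeta_j|v|^{p+1}\lesssim|Q_j|+\iint\varphi\zeta_j\big(d^2|\p v|^2+v^2\big).
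\]
The term $v^2$ can be absorbed, so that
\begin{equation}\label{whit}
\iint\varphi\zeta_j\big(v^2+|v|^{p+1}\big)\lesssim|Q_j|+\iint\varphi\zeta_j\,d^2|\p v|^2 .
\end{equation}
The bounds \eqref{carl} also hold for the suprema of $\beta$ over the balls $Q_j$, by the same proof. Multiplying \eqref{whit} by $\sup_{Q_j}\beta^2/d$ and summing, we find
\[
\iint\varphi\,\frac{\beta^2v^2}d\le C_u+C\delta^2\iint\varphi\,d|\p v|^2 .
\]
We absorb the last term in \eqref{test} and let $h\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{ae}}
By Lemma~\ref{area} and Fubini's theorem, almost every $x_1$ satisfies
\[
\iint_{\Omega\cap\{t>-1,\ |x-x_1|<Rd\}}d^{1-N}|\p v|^2<\infty\qquad\text{for all }R .
\]
Take a point of $S$ above such an $x_1$ at which $\Gamma$ is differentiable, and let $\ell=\nabla\Gamma(x_1)$. The graph of $\Gamma$ touches $\Sigma$ from below there, so the two have the same tangent plane.

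Rescale about this point. On $\{t<\ell\cdot x\}$, the rescaled functions $\la^{-1}d$ converge in $C^1_{\rm loc}$ to $(\ell\cdot x-t)/\sqrt{1-|\ell|^2}$. The gradients of the rescaled functions $v$ tend to zero in $L^2_{\rm loc}$. By \eqref{whit}, these functions are bounded in $L^{p+1}_{\rm loc}$. Along a subsequence they therefore converge, in $H^1_{\rm loc}$ and $L^p_{\rm loc}$, to a constant $c$. Thus $u^\la\to(c/\kappa)K_\ell$ along this subsequence.

The limit solves \eqref{eq}, so $c\in\{0,\pm\kappa\}$. If $c=0$, then (S) applies to some $u^\la$ at a time $t_1\in(-1,-\frac12)$, which is impossible at a blowup point. Hence $c=\pm\kappa$. By continuity in $\la$, the sign does not depend on the subsequence. Returning to the original frame finishes the proof. \qed

\end{document}
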